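# Stability in the Gaussian correlation inequality

Claude

*Autonomous unpublished manuscript*

### A Hessian flow, matrix estimates and the distance to orthogonal cylinders

**Abstract.** Two symmetric convex sets in $\mathbb R^n$ are positively correlated for the Gaussian measure, and they are uncorrelated only if they are cylinders over orthogonal subspaces. We estimate the distance to these equality cases. If $\delta$ is the logarithm of the correlation ratio, the squared Wasserstein distance is bounded by $\sqrt{n\delta}$, up to a universal constant and a logarithmic factor. The sets may have arbitrarily small measure, and the estimate is optimal up to the power of the logarithm. We bound the deficit from below by the overlap of two Hessian matrices along a martingale attached to a fully nonlinear flow. A backward estimate then shows that this overlap persists for an explicit time.

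## Introduction

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$. The *Gaussian correlation inequality* states that
$$\gamma(K\cap L)\ge\gamma(K)\,\gamma(L)\tag{GCI}$$
for all origin-symmetric convex sets $K$ and $L$. It is due to L. Pitt [Pi] if $n=2$ and to T. Royen [Ro] in general. For sets of positive measure, equality holds if and only if, up to null sets, $K=K_0\times E^\perp$ and $L=E\times L_0$ for some subspace $E$: see [DNS, NT]. Our goal is the corresponding *stability* result, that is, an estimate of the distance to such pairs of cylinders in terms of the ratio of the two sides of (GCI).

We work with functions. Call $f:\mathbb R^n\to[0,\infty)$ *admissible* if it is even, log-concave and $\int f\,d\gamma>0$. Such a function is bounded by $f(0)$. Sets are identified with their indicator functions. The *deficit* of two admissible functions is
$$\delta(f,g):=\log\frac{\int fg\,d\gamma}{\int f\,d\gamma\,\int g\,d\gamma}\,.$$
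Let $\mu_f:=f\gamma/\int f\,d\gamma$, and let $\mu_f^E$ and $\gamma^E$ be the marginals of $\mu_f$ and $\gamma$ on a subspace $E$. With $\mathcal W_2$ the quadratic Wasserstein distance, the *distance to the equality cases* is defined by
$$\mathsf d(f,g)^2:=\inf_E\Big(\mathcal W_2^2\big(\mu_f,\ \mu_f^E\otimes\gamma^{E^\perp}\big)+\mathcal W_2^2\big(\mu_g,\ \gamma^E\otimes\mu_g^{E^\perp}\big)\Big)\,.$$
The *covariance defect* $A_f:=I-\mathrm{Cov}(\mu_f)$ satisfies $0\preceq A_f\preceq I$. The *overlap* of two nonnegative matrices is
$$\omega(A,B):=\min_\Pi\big(\mathrm{Tr}\,A(I-\Pi)+\mathrm{Tr}\,B\Pi\big)=\tfrac12\,\mathrm{Tr}\big(A+B-|A-B|\big)\,,$$
where $\Pi$ runs over the orthogonal projections or, equivalently, over all $0\preceq\Pi\preceq I$.

**Theorem A.** *There is a universal constant $C$ such that, for all $n\ge1$ and all admissible $f$ and $g$, with $\delta=\delta(f,g)$,*
$$\mathsf d(f,g)^2\le3\,\omega(A_f,A_g)\le C\,\sqrt{n\,\delta}\ \log^2\Big(e+\frac n\delta\Big)\,.$$
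*The right-hand side is understood as $0$ if $\delta=0$.*

Read in the other direction, this is an improvement of (GCI).

**Theorem B.** *There is a universal constant $c>0$ such that, for all symmetric convex sets $K$, $L$ of positive measure, with $\omega=\omega(A_K,A_L)$,*
$$\gamma(K\cap L)\ge\exp\Big(\frac{c\,\omega^2}{n\,\log^4(e\,n/\omega)}\Big)\,\gamma(K)\,\gamma(L)\,.$$
*In particular, if $A_K\succeq\varepsilon I$ and $A_L\succeq\varepsilon I$, the gain is at least $\exp\big(c\,n\,\varepsilon^2/\log^4(e/\varepsilon)\big)$, whatever the relative position of the sets.*

The powers of $n$ and of $\delta$ in Theorem A cannot be improved.

**Theorem C.** *There is a universal constant $c>0$ with the following property. For every $\eta>0$ there is an integer $k$ such that, in every dimension $n$ which is a multiple of $k$, there are two centered cubes $K$, $L$ with*
$$0<\delta=\delta(K,L)\le\eta\,n\quad\text{and}\quad\mathsf d(K,L)^2\ge c\,\sqrt{n\,\delta}\ \log^{-5/2}(n/\delta)\,.$$
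*Among these examples, there is a sequence along which $\delta\to0$ and $\mathsf d\to\infty$.*

The closest earlier result is due to A. De, S. Nadimpalli and R. Servedio [DNS]. In our notation, it reads
$$\gamma(K\cap L)-\gamma(K)\gamma(L)\ge c\,\min\Big\{a_2,\frac{a_2}{\log^2(1/a_2)}\Big\}\,,\qquad a_2=\tfrac12\,\gamma(K)\gamma(L)\,\mathrm{Tr}(A_KA_L)\,.$$
If $\gamma(K)$ and $\gamma(L)$ are bounded from below, it can be combined with $\omega(A,B)^2\le n\,\mathrm{Tr}(AB)$, a consequence of [Au], to give a bound of the same type as ours. However, it degenerates as the sets shrink, and it never gives more than $\delta\ge\log n+O(1)$. For sets of measure $e^{-cn}$, such as cubes of fixed side, Theorem B gives $\delta\ge c'n$. Another refinement, $\delta\ge-\log\gamma(K+L)$, is proved in [MNT], but it does not identify a subspace $E$. To our knowledge, no stability estimate uniform in the measures of the sets was known.

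Let us outline the method. After a regularization, $-\log f$ and $-\log g$ are taken as initial data of the equation
$$\partial_su=\tfrac12\,\mathrm{Tr}\big[\nabla^2u\,(I+s\nabla^2u)^{-1}\big]\,,$$
whose right-hand side is subadditive on convex functions. In Section 2, this yields
$$\delta\ge\frac1{27}\int_0^{1/2}\mathbb E\,\mathrm{Tr}(A_tB_t)\,dt\,,$$
where $A_t$ and $B_t$ are Hessians evaluated along a martingale, with $A_0=A_f/3$ and $B_0=A_g/3$.

The difficulty is that $A_t$ and $B_t$ could decay, or rotate into orthogonal positions, in a very short time. In Section 3 we prove that a decay of their means is paid for by the deficit, and that their fluctuations are small in a multiplicative sense. In Section 4, each spectral level $\lambda$ is treated on its own time interval, and an integration in $\lambda$ gives Theorem A. The matrix tools are collected in Section 1, and Theorem C is proved in Section 5.

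Throughout, $\|\cdot\|$ is the Hilbert–Schmidt norm, $D_+$ is the positive part of a symmetric matrix $D$, and $P_\sigma$ is the convolution with the centered Gaussian of covariance $\sigma I$. We set $\ell(\lambda):=\log(2e/\lambda)$. The letters $C$ and $c$ denote positive universal constants.

## 1. Covariance defects and the distance to the equality cases

In this section we reduce the geometric statement to an estimate of the overlap, and we bound the overlap by determinants.

### 1.1. Results from the literature

We rely on five classical results.

**(R1)** [Pr] Marginals, and therefore convolutions, of log-concave functions are log-concave.

**(R2)** [BL] If a probability measure $\nu$ has density $h(z)\,e^{-|z-x|^2/(2\sigma)}$ with $h$ log-concave, then $\mathrm{Var}_\nu\,\varphi\le\sigma\int|\nabla\varphi|^2d\nu$. Hence $\mathrm{Cov}(\nu)\preceq\sigma I$. If $\zeta$ is the centered variable and $H$ is symmetric, it also follows that
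$$\mathrm{Var}(\zeta\cdot H\zeta)\le4\,\sigma^2\,\|H\|^2\,.\tag{1.1}$$

**(R3)** [Ca, FGP] If $f$ is admissible, then $\mu_f$ is the image of $\gamma$ by a Lipschitz gradient map $\mathcal T$ with $0\preceq\nabla\mathcal T\preceq I$ a.e.

**(R4)** [Ro, LM] If $f$, $g$ are admissible and $Z$, $Z'$ are independent with law $\gamma$, then $\rho\mapsto\mathbb E\,f(Z)\,g(\rho Z+\sqrt{1-\rho^2}\,Z')$ is nondecreasing on $[0,1]$. This is the form in which Royen proves (GCI). It extends from sets to functions by the layer cake formula.

**(R5)** [BD, Le] Let $W$ be a Brownian motion, and let $b$ be progressively measurable with $\mathbb E\int_0^1|b_t|^2dt<\infty$. For any positive, bounded and continuous $\Phi$,
$$-\log\int\Phi\,d\gamma\le\mathbb E\Big[-\log\Phi\Big(W_1+\int_0^1b_t\,dt\Big)+\frac12\int_0^1|b_t|^2dt\Big]\,.$$

### 1.2. A transport estimate

**Lemma 1.1.** *For all admissible $f$ and $g$, we have $\mathsf d(f,g)^2\le3\,\omega(A_f,A_g)$.*

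*Proof.* Let $\Pi$ be the orthogonal projection onto $E$ and $\Pi^\perp=I-\Pi$. With $\mathcal T$ as in (R3), set $J=I-\nabla\mathcal T$. The Gaussian Poincaré inequality gives $\mathrm{Cov}(\mu_f)\preceq\int(\nabla\mathcal T)^2d\gamma$. Since $J^2\preceq I-(\nabla\mathcal T)^2$, we obtain $\int J^2d\gamma\preceq A_f$.

Let $Z$, $Z'$ be independent with law $\gamma$. The vector
$$Y=\Pi\,\mathcal T(\Pi Z+\Pi^\perp Z')+\Pi^\perp Z$$
has law $\mu_f^E\otimes\gamma^{E^\perp}$. We apply the Poincaré inequality to $\Pi\mathcal T$ in the variables of $E^\perp$, and to the centered map $\Pi^\perp(\mathcal T-\mathrm{id})$ in all variables. This gives
$$\mathbb E|\mathcal T(Z)-Y|^2\le2\int\|\Pi J\Pi^\perp\|^2d\gamma+\int\|\Pi^\perp J\|^2d\gamma\le3\,\mathrm{Tr}(A_f\Pi^\perp)\,.$$
The same holds for $g$ with $E$ and $E^\perp$ exchanged. We add the two estimates and minimize over $\Pi$. ∎

### 1.3. Two matrix inequalities

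**Lemma 1.2.** *Let $A,B\succeq0$ with $A+B\preceq\kappa I$. Let $h$ be smooth on $[0,\kappa]$, with $h(0)=0$ and $\alpha\le-h''\le\beta$. Then*
$$\alpha\,\mathrm{Tr}(AB)\le\mathrm{Tr}\big[h(A)+h(B)-h(A+B)\big]\le\beta\,\mathrm{Tr}(AB)\,.$$

*Proof.* For $r\in[-1,1]$, consider
$$\mathbb G_r=\begin{pmatrix}A&rA^{1/2}B^{1/2}\\ rB^{1/2}A^{1/2}&B\end{pmatrix}\quad\text{and}\quad\Theta(r)=\mathrm{Tr}\,h(\mathbb G_r)\,.$$
The matrices $\mathbb G_r$ and $\mathbb G_{-r}$ are conjugate, and $\mathbb G_1$ has the same nonzero eigenvalues as $A+B$. Hence $\Theta$ is even, the spectrum of $\mathbb G_r$ lies in $[0,\kappa]$, and the quantity to be estimated is
$$\Theta(0)-\Theta(1)=-\int_0^1(1-r)\,\Theta''(r)\,dr\,.$$
In an eigenbasis of $\mathbb G_r$, $\Theta''(r)$ is the sum of the squared entries of $\mathbb G_1-\mathbb G_0$, weighted by divided differences of $h'$ (see [Bh]). The result follows from $\|\mathbb G_1-\mathbb G_0\|^2=2\,\mathrm{Tr}(AB)$. ∎

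For $\lambda>0$, we measure the overlap *at level $\lambda$* by
$$\mathcal I_\lambda(A,B):=\log\det\big(I+\tfrac A\lambda\big)+\log\det\big(I+\tfrac B\lambda\big)-\log\det\big(I+\tfrac{A+B}\lambda\big)\,.$$

**Lemma 1.3.** *Let $A$, $B$, $A'$, $B'$ be symmetric matrices between $0$ and $I$. Then:*

(i) $0\le\mathcal I_\lambda(A,B)\le\min\{\lambda^{-2}\,\mathrm{Tr}(AB),\ n\log(1+1/\lambda)\}$ *and* $\mathrm{Tr}(AB)\le9\,\mathcal I_1(A,B)$.

(ii) $\mathcal I_\lambda(A,B)\le\mathcal I_\lambda(A',B')+\lambda^{-1}\big(\mathrm{Tr}(A-A')_++\mathrm{Tr}(B-B')_+\big)$.

(iii) $\omega(A,B)\le2\int_0^\infty\mathcal I_\lambda(A,B)\,d\lambda$.

*Proof.* Property (i) follows from Lemma 1.2 with $h(x)=\log(1+x/\lambda)$, and from $\mathcal I_\lambda\le\log\det(I+A/\lambda)$.

The gradient of $\mathcal I_\lambda$ with respect to $A$ is $(A+\lambda)^{-1}-(A+B+\lambda)^{-1}$, which lies between $0$ and $I/\lambda$. The same is true with respect to $B$. This proves (ii).

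For (iii), let $R=(\lambda+rA+r'B)^{-1}$. Differentiating the determinant in $r$ and $r'$, we find
$$\mathcal I_\lambda(A,B)=\int_0^1\!\!\int_0^1\mathrm{Tr}(ARBR)\,dr\,dr'\,.$$
Fix $r,r'\in(0,1]$. The matrices $\Pi=r\int_0^\infty RAR\,d\lambda$ and $\Pi'=r'\int_0^\infty RBR\,d\lambda$ are nonnegative, and their sum is the projection onto the range of $A+B$. Therefore
$$\omega(A,B)\le\mathrm{Tr}\,A\Pi'+\mathrm{Tr}\,B\Pi=(r+r')\int_0^\infty\mathrm{Tr}(ARBR)\,d\lambda\,.$$
We bound $r+r'$ by $2$ and integrate in $r$ and $r'$. ∎

### 1.4. Bibliographical comments

Splitting estimates related to Lemma 1.1 appear in [DPF, CF]. The subadditivity contained in Lemma 1.2 goes back to S. Rotfel'd [Rt]. The inequality $\mathcal I_1\ge0$ is (GCI) for Gaussian functions, the case to which the proofs of [Mi, NT] reduce the problem. The pair $(\Pi,\Pi')$ is the quantum measurement of S. Beigi and M. Tomamichel [BT].

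## 2. A Hessian flow and a lower bound for the deficit

Here we obtain the integral lower bound for $\delta$, together with a Poincaré inequality for the martingale that it involves.

### 2.1. Estimates for the heat flow

**Lemma 2.1.** *Let $h$ be bounded, log-concave and not a.e. zero, and let $p(\sigma,x)=-\log P_\sigma h(x)$. Then*
$$\partial_\sigma p=\tfrac12\Delta p-\tfrac12|\nabla p|^2\,,\qquad0\preceq\nabla^2p\preceq\frac I\sigma\,,\qquad\|\partial_\xi\nabla^2p\|\le\frac{2\,|\xi|}{\sigma^{3/2}}\quad\forall\,\xi\in\mathbb R^n\,.$$
*All derivatives in $x$ of order at least two are bounded, locally uniformly in $\sigma>0$.*

*Proof.* The first identity is the heat equation. Let $\nu$ be the probability measure proportional to $h(z)\,e^{-|z-x|^2/(2\sigma)}$, and let $\zeta$ be its centered variable. Then
$$\nabla^2p=\frac I\sigma-\frac{\mathrm{Cov}(\nu)}{\sigma^2}\,,\qquad\mathrm{Tr}\big(H\,\partial_\xi\nabla^2p\big)=-\frac{\mathrm{Cov}(\zeta\cdot H\zeta,\ \zeta\cdot\xi)}{\sigma^3}\,.$$
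Both bounds follow from (R2) and (1.1). Up to powers of $\sigma$, the higher derivatives are cumulants of $\nu$, and (R2) bounds them independently of $x$. ∎

### 2.2. A change of variables

Let $\mathcal R$ be the set of the functions $P_1h$ with $h$ as in Lemma 2.1. For $\Phi\in\mathcal R$ and $s\in[0,1]$, let $p_s=-\log P_s\Phi$, so that $0\preceq\nabla^2p_s\preceq I/(1+s)$.

The map $x\mapsto x-s\nabla p_s(x)$ has a symmetric Jacobian between $I/(1+s)$ and $I$. It is therefore a diffeomorphism of $\mathbb R^n$, and we denote its inverse by $m\mapsto x_s(m)$. The *transform* of $\Phi$ is
$$u_s(m):=p_s(x)-\tfrac s2\,|\nabla p_s(x)|^2\,,\qquad x=x_s(m)\,.$$
It is smooth, and $u_0=-\log\Phi$. For $s>0$, the function $x\mapsto p_s(x)-|x-m|^2/(2s)$ has Hessian at most $-I/2$ and reaches its maximum $u_s(m)$ at $x_s(m)$. Hence
$$p_s(x')-\frac{|x'-m|^2}{2s}\le u_s(m)-\frac14\,|x'-x_s(m)|^2\quad\forall\,x'\in\mathbb R^n\,.\tag{2.1}$$
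If $\Phi$ is even, then $x_s(0)=0$ and $u_1(0)=-\log\int\Phi\,d\gamma$.

**Lemma 2.2.** *Let $\mathsf A(s,m)=\nabla^2p_s(x_s(m))$, $S=\nabla^2u_s(m)$ and $h_s(x)=\frac x{2(1+sx)}$. Then*
$$\partial_su=\mathrm{Tr}\,h_s(S)\,,\qquad0\preceq\mathsf A\preceq S\preceq I\,,\qquad\|\partial_\xi S\|\le6\,|\xi|\,.$$

*Proof.* By the envelope theorem, $\nabla u_s(m)=\nabla p_s(x)$ and
$$\partial_su=\partial_sp+\tfrac12|\nabla p|^2=\tfrac12\,\mathrm{Tr}\,\mathsf A\,.$$
Since $\nabla x_s=(I-s\mathsf A)^{-1}$, we have $S=\mathsf A(I-s\mathsf A)^{-1}$, that is, $\mathsf A=S(I+sS)^{-1}$. The first two claims follow.

The derivative of $S$ involves three factors $(I-s\mathsf A)^{-1}$, each of operator norm at most $1+s$. By Lemma 2.1, $\|\partial_\xi S\|\le2(1+s)^{3/2}|\xi|\le6|\xi|$. ∎

### 2.3. The martingale of a pair

Let $\Phi,\Psi\in\mathcal R$ have transforms $u$, $v$, with Hessians $S$, $S'$, and let $U=u+v$. From now on $s=1-t$. As functions of $(t,m)$, we define
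$$\Gamma:=\big(I+s(S+S')\big)^{-1},\qquad\mathsf c:=\frac{\|I-\Gamma\|^2}{2s}\,,\qquad\mathsf g:=\mathrm{Tr}\big[h_s(S)+h_s(S')-h_s(S+S')\big]\,.$$
The matrix $(I-\Gamma)/s$ is bounded, and $\|\partial_\xi\Gamma\|\le12\,|\xi|$. Since $-h_s''(x)=s/(1+sx)^3$, Lemma 1.2 with $\kappa=2$ gives
$$\mathsf g\ge0\,,\qquad\text{and}\qquad\mathsf g\ge\tfrac1{27}\,\mathrm{Tr}(SS')\quad\text{if }t\le\tfrac12\,.\tag{2.2}$$
The *martingale of the pair* $(\Phi,\Psi)$ is the solution of $dM_t=\Gamma(t,M_t)\,dW_t$.

**Proposition 2.3.** *The following properties hold.*

(i) *If $M$ starts from $m$ at time $t_0$, and $t_0\le t_1\le1$, then*
$$\mathbb E\,U_{1-t_1}(M_{t_1})+\mathbb E\int_{t_0}^{t_1}(\mathsf c+\mathsf g)\,dt=U_{1-t_0}(m)\,.$$

(ii) *Let $\Gamma'$ be any progressively measurable matrix process such that $(I-\Gamma'_t)/(1-t)$ is bounded. Then*
$$-\log\int\Phi\Psi\,d\gamma\le\mathbb E\,U_0\Big(\int_0^1\Gamma'_t\,dW_t\Big)+\mathbb E\int_0^1\frac{\|I-\Gamma'_t\|^2}{2(1-t)}\,dt\,.$$

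(iii) *If $M_0=0$ and $\varphi$ is smooth with bounded derivatives, then*
$$\mathrm{Var}\,\varphi(M_t)\le t\,e^{144\,t}\,\mathbb E|\nabla\varphi(M_t)|^2\,.$$

*Proof.* With $\Sigma=S+S'$, a direct computation gives $\frac12\mathrm{Tr}(\Gamma^2\Sigma)+\mathsf c=\mathrm{Tr}\,h_s(\Sigma)$. By Itô's formula and Lemma 2.2, the drift of $U_{1-t}(M_t)$ is
$$-\partial_sU+\tfrac12\mathrm{Tr}(\Gamma^2\Sigma)=-\mathsf c-\mathsf g\,.$$
As $\nabla U$ grows at most linearly, (i) follows.

For (ii), apply (R5) with $b_t=\int_0^t\frac{\Gamma'_r-I}{1-r}\,dW_r$. By Fubini's theorem,
$$W_1+\int_0^1b_t\,dt=\int_0^1\Gamma'_t\,dW_t\quad\text{and}\quad\mathbb E\int_0^1|b_t|^2dt=\mathbb E\int_0^1\frac{\|I-\Gamma'_t\|^2}{1-t}\,dt\,.$$

For (iii), let $\varphi_r(m)=\mathbb E[\varphi(M_t)\mid M_r=m]$ for $r\le t$. Itô's formula and $0\preceq\Gamma\preceq I$ give
$$\mathrm{Var}\,\varphi(M_t)\le\int_0^t\mathbb E|\nabla\varphi_r(M_r)|^2dr\,.$$
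The derivative $J$ of the stochastic flow in a direction $\xi$ solves $dJ=(\partial_J\Gamma)\,dW$ with $J_r=\xi$. Hence $\mathbb E|J_t|^2\le e^{144t}|\xi|^2$. Since $\xi\cdot\nabla\varphi_r=\mathbb E[\nabla\varphi(M_t)\cdot J_t]$, the Cauchy–Schwarz inequality gives
$$|\nabla\varphi_r(m)|^2\le e^{144t}\,\mathbb E\big[|\nabla\varphi(M_t)|^2\mid M_r=m\big]\,,$$
which completes the proof. ∎

For even $\Phi$ and $\Psi$, and with $M_0=0$, (i) and (ii) combine into
$$\delta(\Phi,\Psi)\ge\mathbb E\int_0^1\mathsf g\,dt\ge0\,.\tag{2.3}$$

### 2.4. Regularization of the data

Until the end of Section 4, we fix admissible functions $f$, $g$ and a positive number $\delta\ge\delta(f,g)$. Let
$$\tilde f=f(\cdot/\sqrt3)\,,\qquad\tilde g=g(\cdot/\sqrt3)\,,\qquad F=P_2\tilde f\,,\qquad G=P_2\tilde g\,.$$
By (R1), $F$ and $G$ are even elements of $\mathcal R$. They have the same Gaussian integrals as $f$ and $g$. Moreover $\int FG\,d\gamma$ is the quantity of (R4) at $\rho=1/3$, so that $\delta(F,G)\le\delta$.

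From here on, $u$, $v$, $U$ and $M$ refer to the pair $(F,G)$, with $M_0=0$. We set $A_t=\mathsf A(1-t,M_t)$ for the function $F$, and we define $B_t$ in the same way for $G$. Their means are denoted by $\bar A_t$ and $\bar B_t$.

The formula for $\nabla^2p$ in the proof of Lemma 2.1, at $\sigma=3$ and $x=0$, gives $A_0=A_f/3$ and $B_0=A_g/3$. By (2.2), (2.3) and Lemma 2.2,
$$\int_0^{1/2}\mathbb E\,\mathrm{Tr}(A_tB_t)\,dt\le27\,\delta\,.\tag{2.4}$$

### 2.5. Bibliographical comments

The transform $u_s$ is a sup-convolution as in [LL]. The passage from a drift to a martingale in Proposition 2.3 (ii) comes from the work of R. Eldan, D. Mikulincer and A. Zhai [EMZ, EM]. Inequality (2.3) contains (GCI) for regular functions. We claim no novelty for this qualitative consequence: an entropic form of (GCI) and a tilted version can be found in [CO]. What we need is the remainder $\mathsf g$.

## 3. The Hessians at short times

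The process $A_t$ is not a martingale, because $M$ also depends on $g$. We control its mean by a variational argument and its fluctuations by a pointwise estimate. Everything that follows applies equally to $B_t$.

### 3.1. The mean

**Lemma 3.1.** *For every $t\in[0,1/2]$, we have $\|(A_0-\bar A_t)_+\|^2\le72\,\delta$. In particular, $\mathrm{Tr}(A_0-\bar A_t)_+\le9\sqrt{n\delta}$.*

*Proof.* We perturb the regularization of $f$. For a symmetric matrix $H$ with $\|H\|_{\rm op}\le1/2$, let $F_H$ be the convolution of $\tilde f$ with the centered Gaussian of covariance $2(I-H)^{-1}$. This covariance is at least $\frac43I$, so $F_H$ is an even element of $\mathcal R$. Let $p_s^H=-\log P_sF_H$, let $u^H$ be the transform of $F_H$, and let
$$\Lambda(H)=\log\int F_H\,G\,d\gamma\,.$$
If $Y$ is a centered Gaussian of covariance $2I$, then
$$F_H(x)=\det(I-H)^{1/2}\ \mathbb E\big[\tilde f(x+Y)\,e^{Y\cdot HY/4}\big]\,.$$

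*Step 1. Effect on the transform.* Let $Z$ have law $\gamma$ and be independent of $Y$. Consider the law of $(Z,Y)$ reweighted by $\tilde f(x+\sqrt sZ+Y)$. By Gaussian integration by parts, $Y\otimes Y$ has mean
$$2I-4\,\nabla^2p_s(x)+4\,\nabla p_s(x)\otimes\nabla p_s(x)$$
under this law. Jensen's inequality and $\log\det(I-H)+\mathrm{Tr}\,H\ge-\|H\|^2$ then give
$$p_s^H(x)\le p_s(x)+\mathrm{Tr}\big(H\nabla^2p_s(x)\big)-\nabla p_s(x)\cdot H\nabla p_s(x)+\tfrac12\|H\|^2\,.\tag{3.1}$$

Assume from now on that $H\succeq0$, so that the gradient term can be dropped. By Lemma 2.1, the trace term is $2\|H\|$-Lipschitz in $x$. We subtract $|x-m|^2/(2s)$ and maximize in $x$, using (2.1) and $2\|H\|r-r^2/4\le4\|H\|^2$. We obtain
$$u_s^H(m)\le u_s(m)+\mathrm{Tr}\big(H\,\mathsf A(s,m)\big)+\tfrac92\|H\|^2\,.\tag{3.2}$$

*Step 2. Two lower bounds for $\Lambda$.* Apply (2.3) to the pair $(F_{-H},G)$, and (3.1) to $-H$ with $s=1$ and $x=0$. This gives
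$$\Lambda(-H)\ge-U_1(0)+\mathrm{Tr}(HA_0)-\tfrac12\|H\|^2\,.$$

Next, apply Proposition 2.3 (ii) to the pair $(F_H,G)$, with the following control. We run $M$ up to time $t$, and then we run the martingale of $(F_H,G)$ starting from $M_t$. Using Proposition 2.3 (i) on both intervals, $\mathsf g\ge0$ and (3.2), we find
$$-\Lambda(H)\le\mathbb E\big[(u_s^H+v_s)(M_t)\big]+\mathbb E\int_0^t\mathsf c\,dr\le U_1(0)+\mathrm{Tr}(H\bar A_t)+\tfrac92\|H\|^2\,.$$

*Step 3. An upper bound for $\Lambda$.* For $r\in[-1,1]$, concavity of $\log\det$ gives
$$\frac{d^2}{dr^2}\Lambda(rH)\le\frac1{16}\,\mathrm{Var}(Y\cdot HY)\,,$$
where $Y$ now has a density proportional to
$$e^{-y\cdot(I-rH)y/4}\int\tilde f(x+y)\,G(x)\,d\gamma(x)\,.$$
This density is even. By (R1), it satisfies the assumption of (R2) with $\sigma=4$. By (1.1), the second derivative is at most $4\|H\|^2$, so that
$$\Lambda(H)+\Lambda(-H)\le2\Lambda(0)+4\|H\|^2\,.$$

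*Step 4. Conclusion.* Since $\Lambda(0)+U_1(0)=\delta(F,G)\le\delta$, Steps 2 and 3 yield
$$\mathrm{Tr}\big(H(A_0-\bar A_t)\big)\le2\,\delta+9\,\|H\|^2\,.$$
We choose $H=\frac1{18}(A_0-\bar A_t)_+$. ∎

### 3.2. A backward estimate

The next lemma is a gradient bound with an arbitrary matrix weight. Its constant depends only logarithmically on the size of the weight.

**Lemma 3.2.** *Let $p$ be as in Lemma 2.1, $\sigma\ge2$ and $\lambda\in(0,1]$. Let $N$ be symmetric and positive definite, with $I/2\preceq N^2\preceq I/\lambda$. Then $X(x)=N\big(\nabla^2p(\sigma,x)+\lambda\big)N$ satisfies*
$$\sum_{k=1}^n\|\partial_kX^{1/2}\|^2\le70\,\ell(\lambda)\,\mathrm{Tr}\,X\,.$$

*Proof.* For $X\succ0$ with eigenvalues $x_i$, and for symmetric $T$ written in an eigenbasis of $X$, let
$$Q(X;T):=\sum_{i,j}\frac{T_{ij}^2}{x_i+x_j}=\sup_{Z=Z^{\mathsf T}}\big(2\,\mathrm{Tr}(TZ)-2\,\mathrm{Tr}(ZXZ)\big)\,.$$
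The second expression shows that $Q$ is jointly convex, and nonincreasing in $X$. The derivative of $X^{1/2}$ in the direction $T$ has entries $T_{ij}/(\sqrt{x_i}+\sqrt{x_j})$, so its squared norm is at most $Q(X;T)$. It is therefore enough to bound $\sum_kQ(X;\partial_kX)$.

*Step 1. An auxiliary diffusion.* For $r\in[0,1]$, let
$$dY_r=-\nabla p(\sigma-r,Y_r)\,dr+dW_r\,,\qquad Y_0=x\,.$$
We evaluate $\mathsf A=\nabla^2p$ and $T_k=\partial_k\mathsf A$ at $(\sigma-r,Y_r)$. Set $X_r=N(\mathsf A+\lambda)N$ and $\hat T_k=NT_kN$. Then $0\preceq\mathsf A\preceq I$ and $\frac\lambda2I\preceq X_r\preceq\frac2\lambda I$.

Differentiating the equation for $p$ two and three times, we obtain
$$d\mathsf A=\mathsf A^2dr+\sum_kT_k\,dW^k,\qquad dT_k=\Big(\mathsf AT_k+T_k\mathsf A+\sum_l\mathsf A_{kl}T_l\Big)dr+d(\text{martingale})\,.$$
Since $\mathsf A^2\preceq\mathsf A$, we have $\mathbb EX_r\preceq e\,X_0$.

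*Step 2. Two integrated bounds.* The drift of $\mathrm{Tr}(N\mathsf A^2N)$ is $2\,\mathrm{Tr}(N\mathsf A^3N)+\sum_k\|T_kN\|^2$. Hence
$$\mathbb E\int_0^1\sum_k\|T_kN\|^2dr\le e\,\mathrm{Tr}\,X_0\,.\tag{3.3}$$

The second derivative of $\mathrm{Tr}(X\log X)$ in the direction $T$ is
$$\sum_{i,j}T_{ij}^2\,\frac{\log x_i-\log x_j}{x_i-x_j}\ge2\,Q(X;T)\,.$$
So the drift of $\mathrm{Tr}(X_r\log X_r)$ is at least
$$\mathrm{Tr}\big[(I+\log X_r)N\mathsf A^2N\big]+\sum_kQ(X_r;\hat T_k)\,.$$
Using $\|\log X_r\|_{\rm op}\le\ell(\lambda)$ and $0\preceq N\mathsf A^2N\preceq X_r$, we obtain
$$\mathbb E\int_0^1\sum_kQ(X_r;\hat T_k)\,dr\le(2e+1)\,\ell(\lambda)\,\mathrm{Tr}\,X_0\le7\,\ell(\lambda)\,\mathrm{Tr}\,X_0\,.\tag{3.4}$$

*Step 3. Back to $r=0$.* Integrate the equation for $T_k$ from $0$ to $r$, and average over $r\in[0,1]$. This gives
$$\hat T_k\big|_{r=0}=\mathbb E\int_0^1\big(V_k-(1-r)\,V'_k\big)\,dr\,,$$
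where
$$V_k=\sum_l\big(I-(1-r)\mathsf A\big)_{kl}\,\hat T_l\,,\qquad V'_k=N(\mathsf AT_k+T_k\mathsf A)N\,.$$
As $I-(1-r)\mathsf A$ is a contraction, $\sum_kQ(X_r;V_k)\le\sum_kQ(X_r;\hat T_k)$.

Next, write $V'_k=X_r^{1/2}\Omega_k+\Omega_k^{\mathsf T}X_r^{1/2}$ with $\Omega_k=X_r^{-1/2}N\mathsf A\,T_kN$. We have
$$\|X_r^{-1/2}N\mathsf A\|_{\rm op}^2=\|\mathsf A(\mathsf A+\lambda)^{-1}\mathsf A\|_{\rm op}\le1\,.$$
The Cauchy–Schwarz inequality, applied entry by entry, gives
$$Q(X_r;V'_k)\le2\|\Omega_k\|^2\le2\|T_kN\|^2\,.$$

Finally, we use $\mathbb E\int_0^1X_r\,dr\preceq eX_0$, the convexity and monotonicity of $Q$, and then (3.3) and (3.4):
$$\sum_kQ\big(X_0;\hat T_k|_{r=0}\big)\le2e\ \mathbb E\int_0^1\sum_k\big(Q(X_r;V_k)+Q(X_r;V'_k)\big)\,dr\le e\,\big(14\,\ell(\lambda)+4e\big)\,\mathrm{Tr}\,X_0\,.$$
Since $\ell(\lambda)\ge1$, this is at most $70\,\ell(\lambda)\,\mathrm{Tr}\,X_0$. ∎

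### 3.3. The fluctuations

**Lemma 3.3.** *For all $t\in[0,1/2]$ and $\lambda\in(0,1]$,*
$$\log\det(\bar A_t+\lambda)-\mathbb E\log\det(A_t+\lambda)\le C\,t\,n\,\ell(\lambda)^2\,.$$

*Proof.* Let $N=(\bar A_t+\lambda)^{-1/2}$ and $X=N(A_t+\lambda)N$. Then $\mathbb EX=I$ and $X\succeq\frac\lambda2I$.

As a function of $M_t$, the matrix $X$ is the function of Lemma 3.2, with $h=\tilde f$ and $\sigma=2+s$, composed with the $2$-Lipschitz map $x_s$. Let $R=\mathbb EX^{1/2}$. Proposition 2.3 (iii), applied to each entry of $X^{1/2}$, gives
$$n-\mathrm{Tr}\,R^2=\mathbb E\|X^{1/2}-R\|^2\le C\,t\,\ell(\lambda)\,\mathbb E\,\mathrm{Tr}\,X=C\,t\,n\,\ell(\lambda)\,.$$
Since $R^2\preceq\mathbb EX=I$, we have $\mathrm{Tr}\,R\ge\mathrm{Tr}\,R^2$. Hence
$$\mathbb E\|X^{1/2}-I\|^2=2\,(n-\mathrm{Tr}\,R)\le C\,t\,n\,\ell(\lambda)\,.$$

For $y>0$, we have $y-1-\log y\le(y-1)^2\big(1+\log_+(1/y)\big)$. For $y<1$, this is seen by expanding both sides in powers of $1-y$. With $y=\sqrt x$, it follows that
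$$x-1-\log x\le3\,\ell(\lambda)\,(\sqrt x-1)^2\quad\forall\,x\ge\lambda/2\,.$$
The quantity to be estimated equals $\mathbb E\,\mathrm{Tr}(X-I-\log X)$, and the result follows. ∎

### 3.4. Bibliographical comments

The diffusion in Lemma 3.2 is the Föllmer process, see [Le, EM]. Bounding a gradient by an entropy at a later time is a classical idea for scalar functions, as in [Ha] and in the reverse logarithmic Sobolev inequality of [BGL]. Lemma 3.2 is a matrix version for the Hessian of $\log P_\sigma h$. Logarithmic comparisons between consecutive derivatives are also at the root of the quantitative correlation inequalities of M. Talagrand [Ta] and R. Eldan [El] for monotone sets.

## 4. Proof of the stability results

We now combine (2.4) with Lemmas 3.1 and 3.3, one spectral level at a time. Let $\varepsilon:=\sqrt{\delta/n}$.

### 4.1. The overlap at a given level

**Proposition 4.1.** *If $\varepsilon\le\lambda\le1$, then $\mathcal I_\lambda(A_0,B_0)\le C\,n\,\varepsilon\,\ell(\lambda)/\lambda$.*

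*Proof.* Let $t\in[0,1/2]$. By Lemma 1.3 (ii) and Lemma 3.1,
$$\mathcal I_\lambda(A_0,B_0)\le\mathcal I_\lambda(\bar A_t,\bar B_t)+\frac{18\,n\,\varepsilon}\lambda\,.$$
We apply Lemma 3.3 to the first two determinants in $\mathcal I_\lambda(\bar A_t,\bar B_t)$, and Jensen's inequality to the third one. With Lemma 1.3 (i), this gives
$$\mathcal I_\lambda(\bar A_t,\bar B_t)\le\mathbb E\,\mathcal I_\lambda(A_t,B_t)+C\,t\,n\,\ell(\lambda)^2\le\frac{\mathbb E\,\mathrm{Tr}(A_tB_t)}{\lambda^2}+C\,t\,n\,\ell(\lambda)^2\,.$$
Let us average over $t\in[0,T]$ with $T\le1/2$. By (2.4),
$$\mathcal I_\lambda(A_0,B_0)\le\frac{27\,n\,\varepsilon^2}{T\,\lambda^2}+C\,T\,n\,\ell(\lambda)^2+\frac{18\,n\,\varepsilon}\lambda\,.$$
The choice $T=\varepsilon/\big(2\,\lambda\,\ell(\lambda)\big)$ completes the proof. ∎

### 4.2. Proof of Theorem A

The first inequality is Lemma 1.1. For the second one, we may assume that $\varepsilon\le1$, because $\omega(A_f,A_g)\le n$. We split the integral of Lemma 1.3 (iii) for $(A_0,B_0)$ into three parts.

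- By Lemma 1.3 (i), the interval $(0,\varepsilon)$ contributes at most $n\,\varepsilon\,\ell(\varepsilon)$.
- By Proposition 4.1, the interval $(\varepsilon,1)$ contributes at most $C\,n\,\varepsilon\,\ell(\varepsilon)^2$.
- By Lemma 1.3 (i) and Proposition 4.1, the interval $(1,\infty)$ contributes at most $\mathrm{Tr}(A_0B_0)\le9\,\mathcal I_1(A_0,B_0)\le C\,n\,\varepsilon$.

Hence
$$\omega(A_f,A_g)=3\,\omega(A_0,B_0)\le C\,n\,\varepsilon\,\ell(\varepsilon)^2\,.\tag{4.1}$$
We have $n\varepsilon=\sqrt{n\delta}$ and $\ell(\varepsilon)\le2\log(e+n/\delta)$. It remains to take $\delta=\delta(f,g)$ if this number is positive, and to let $\delta\to0$ otherwise. ∎

### 4.3. Proof of Theorem B

Let $x=\omega/n$, which we may assume to lie in $(0,1]$, and take $\delta=\delta(K,L)$. There is nothing to prove if $\varepsilon\ge1$. Otherwise (4.1) first gives $x\le C\sqrt\varepsilon$, so that $\ell(\varepsilon)\le C\log(e/x)$. Using (4.1) again, we obtain $\varepsilon\ge c\,x/\log^2(e/x)$, which is the claimed inequality.

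The last statement of the theorem follows because a lower bound on both matrices by a multiple of $I$ gives the same lower bound on $\omega/n$. ∎

## 5. Discussion of the method

### 5.1. Optimality: proof of Theorem C

Let $k$ be a large power of $2$, $a=k^{1/4}$, and let $n$ be a multiple of $k$. Let $K=[-a,a]^n$. Let $L$ be the image of $K$ by a block diagonal orthogonal matrix whose blocks are normalized Hadamard matrices of size $k$.

*Step 1. The deficit.* Two standard Gaussian variables with correlation at most $r$ both exceed $a$ with probability at most $e^{-a^2/(1+r)}$. In one block, the correlations between the two coordinate systems are $\pm k^{-1/2}=\pm a^{-2}$.

By a union bound, the complements of the two $k$-dimensional cubes intersect in a set of measure at most $4e\,k^2e^{-a^2}$. This also bounds the covariance of the two cubes. For large $k$, the product of their measures is at least $1/2$. Summing over the $n/k$ blocks, we obtain
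$$\delta(K,L)\le22\,n\,a^4\,e^{-a^2}\,.\tag{5.1}$$

*Step 2. A tail estimate.* Let $E$ be any subspace and $\Pi$ the projection onto $E$. Exchanging the roles of $K$ and $L$ if necessary, we assume that $\dim E^\perp\ge n/2$. Then at least $n/3$ indices $i$ satisfy $\theta:=|(I-\Pi)e_i|^2\ge1/4$.

Fix such an index, and let $w=\Pi e_i$ and $b=a+1/a$. For large $a$, we have $b\,|w|\le0.9\,a$. Under $\mu_K^E\otimes\gamma^{E^\perp}$, the $i$-th coordinate is distributed as $w\cdot X+\sqrt\theta\,Z$, where $X$ has law $\mu_K$ and $Z$ is an independent standard Gaussian variable.

Let $q$ be the probability that this coordinate exceeds $b$. We shift the Gaussian variables by $b\,(w,\sqrt\theta)$, a vector of length $b$, and find
$$\gamma(K)\,q=e^{-b^2/2}\ \mathbb E\big[\mathbf 1_K(X'+bw)\,e^{-b\zeta}\,\mathbf 1_{\zeta>0}\big]\,,\qquad\zeta=w\cdot X'+\sqrt\theta\,Z\,,$$
where $X'$ has law $\gamma$. Given $X'$ with $|w\cdot X'|\le3$, the event $0<\zeta<1/b$ has probability at least $c/b$. Therefore
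$$\gamma(K)\,q\ge\frac ca\,e^{-a^2/2}\ \gamma\big((K-bw)\cap\{|w\cdot x|\le3\}\big)\,.$$

Let $\kappa(y)$ be the logarithm of the Gaussian measure of $[-a-y,a-y]$. This function is even. For large $a$, it satisfies $|\kappa''|\le a^{-2}$ on $|y|\le0.9\,a$, because both endpoints are then at distance at least $a/10$ from the origin. It follows that $\gamma(K-bw)\ge\gamma(K)/2$.

Under $\gamma$ conditioned on $K-bw$, the coordinates are independent, with means $\kappa'(bw_j)$ and variances at most $1$. So $w\cdot x$ has a mean of modulus at most $b/a^2\le1$, and variance at most $1$. By Chebyshev's inequality, $|w\cdot x|\le3$ with conditional probability at least $3/4$. Altogether, $q\ge c\,e^{-a^2/2}/a$.

*Step 3. Conclusion.* Since $\mu_K$ is supported in $K$, the squared Wasserstein distance is at least the mean of $\mathrm{dist}(\cdot,K)^2$ under $\mu_K^E\otimes\gamma^{E^\perp}$. Each of the indices of Step 2 contributes at least $q/a^2$ to this mean. Hence
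$$\mathsf d(K,L)^2\ge c\,n\,a^{-3}\,e^{-a^2/2}\,.\tag{5.2}$$
In particular $\delta>0$, by Theorem A. From (5.1) and (5.2), we get $\mathsf d^2\ge c\,a^{-5}\sqrt{n\delta}$ and $a^2\le2\log(n/\delta)$, and $\delta/n$ is arbitrarily small for large $k$. This proves the first statement.

If $n$ is of order $e^{3a^2/4}$, then $\delta\to0$ and $\mathsf d\to\infty$ as $k\to\infty$. ∎

### 5.2. Some remarks

(i) No compactness argument is used, so the constant in Theorem A can be computed from the proof. We have not tried to make it small.

(ii) Theorems A and C leave a gap between the powers $2$ and $-5/2$ of the logarithm. We do not determine the exact power.

(iii) In view of (2.4) and [DNS], one might expect $\delta$ to control $\mathrm{Tr}(A_KA_L)$ up to logarithms. This is false. If $K$ is the centered ball of measure $1/2$, then $\delta(K,L)\le\log2$ for every $L$, while $A_K$ is a multiple of $I$ of order $n^{-1/2}$. If $L$ is a very small ball, $\mathrm{Tr}(A_KA_L)$ is of order $\sqrt n$. This explains why the time $T$ in Proposition 4.1 has to depend on the deficit.

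(iv) The inequality (GCI) also holds for non-symmetric convex sets with Gaussian barycenter at the origin [NT]. Our regularization relies on (R4), so this case is not covered here.
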